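\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}{Corollary}[MainThm]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\Diam}{\mathrm{Diam}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tv}[1]{[\![\,#1\,]\!]}

\begin{document}

\title{Isodiametric inequalities and deterministic time}
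\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated group embeds in a finitely presented group
with an isodiametric function $\preceq d$ if and only if its word problem is
accepted by a deterministic Turing machine whose time function $T$ satisfies
$\log T\preceq d$. We deduce that, up to equivalence, the minimal isodiametric
functions of finitely presented groups are exactly the logarithms of
deterministic time functions.

\medskip
\noindent{\footnotesize \textbf{2020 Mathematics Subject Classification:}
20F10, 20F65, 20F05, 68Q15\\
\emph{Key words and phrases:} isodiametric function, Higman embedding, word
problem, compression word}
\end{abstract}

\section{Introduction}

We determine which finitely generated groups embed in a finitely presented
group that satisfies a prescribed isodiametric inequality. For polynomial
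inequalities the answer is as follows.

\begin{MainThm}\label{thmA}
Let $k\geq 1$ be an integer. A finitely generated group embeds in a finitely
presented group with an isodiametric function $O(n^k)$ if and only if its word
problem can be decided by a deterministic Turing machine in time $2^{O(n^k)}$.
\end{MainThm}

Thus a finitely generated group embeds in a finitely presented group with a
polynomial isodiametric function exactly when its word problem is in EXPTIME.

A word $w$ that represents the identity in a finitely presented group $G$ is
freely equal to a product of conjugates $xr^{\pm1}x^{-1}$ of defining relators.
An \emph{isodiametric function} bounds the lengths of the conjugators $x$ in
terms of the length of $w$, with no restriction on the number of factors.
Geometrically, it bounds the diameter of a van~Kampen diagram for $w$
\cite{Ger93,Gromov}. We write $\Diam_G$ for the minimal isodiametric function.
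Up to the equivalence $\simeq$ recalled in \S2, it does not depend on the
finite presentation.

Theorem~\ref{thmA} is a special case of a statement in which the bound is
arbitrary. The \emph{time function} $T(n)$ of a deterministic Turing machine is
the greatest number of steps it takes on an accepted input of length at most
$n$, with the convention that $T(n)\geq2$. The machine need not halt on other
inputs. It \emph{accepts the word problem} of a group if the inputs it accepts
are precisely the words that represent the identity.

\begin{MainThm}\label{thmB}
Let $\Gamma$ be a finitely generated group and let $d:\N\to[0,\infty)$ be
non-decreasing. The following are equivalent.
\begin{enumerate}
\item[\textup{(1)}] The word problem of $\Gamma$ is accepted by a deterministic
Turing machine whose time function $T$ satisfies $\log T\preceq d$.
\item[\textup{(2)}] $\Gamma$ is an undistorted subgroup of a finitely presented
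group $G$ with $\Diam_G\preceq d$.
\item[\textup{(3)}] $\Gamma$ is a subgroup of a finitely presented group $G$
with $\Diam_G\preceq d$.
\end{enumerate}
\end{MainThm}

The function $d$ is not assumed to be computable or superadditive. To obtain
Theorem~\ref{thmA}, take $d(n)=n^k$ and turn the accepting machine into a
deciding one by giving it a clock.

The implication (3)$\Rightarrow$(1) is a known consequence of Stallings folding
(see \cite[\S5]{Birget} and Lemma~\ref{folding}). Our work lies in proving
(1)$\Rightarrow$(2). The difficulty is already present for $d(n)=n$. A
computation of $2^n$ steps may use $2^n$ tape cells, so its configurations
cannot be written out as words of length $O(n)$.

We get round this with the \emph{compression words} of Gersten, Holt and Riley
\cite[\S3]{GHR}. In their proof of the isoperimetric inequality for nilpotent
groups, a large power $z^s$ is stored as a short word modelled on the digits of
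$s$. Their key observation is that the word for $s$ can be changed into the
word for $s+1$ without passing through long words, so that a long count can be
run in a small space. We use a binary version of this counter, and use it to
hold \emph{addresses}. Each entry of the space--time table of a computation has
an address $v\in\Z^4$. To it we attach words of length $O(\log\norm v)$ whose
values, in the alternating group $A_5$, encode that entry. Finitely many
relators impose the transition rule at every address, with conjugators about as
long as the compressed address. The table can then be evaluated entry by entry.
This may use an enormous number of relators, but the conjugators do not grow,
because earlier entries are only ever substituted at the front of a word.
Finally, acceptance of $w$ is converted into a relation in a wreath product, and
from there into the relation $w=1$ in $\Gamma$.

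\medskip
The theorem shows that even a linear isodiametric inequality is compatible with
a provably intractable word problem.

\begin{MainCor}\label{complete}
There is a finitely presented group with a linear isodiametric function whose
word problem is \textup{EXPTIME}-complete. In particular its word problem
cannot be solved in polynomial time.
\end{MainCor}

In the other direction, every finitely generated group with a polynomial-time
word problem is an undistorted subgroup of a finitely presented group with a
linear isodiametric function. An example is Baumslag's group
$\langle a,t\mid a^{a^t}=a^2\rangle$ \cite{MUW}. No iterated exponential bounds
its Dehn function \cite{Ger92}, and so, by the double exponential inequality of
Cohen and Gersten \cite{Cohen,Ger91}, none is an isodiametric function for it.

\medskip
Theorem~\ref{thmB} loses nothing in either direction. Combined with a diagonal
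argument, it therefore tells us which functions occur as $\Diam_G$.

\begin{MainThm}\label{thmC}
A non-decreasing function is equivalent to $\Diam_G$ for some finitely
presented group $G$ if and only if it is equivalent to $\log T$ for the time
function $T$ of some deterministic Turing machine.
\end{MainThm}

For instance, a non-decreasing $d:\N\to\N$ occurs whenever $d(n)$ can be
computed in time $2^{O(n+d(n))}$, since a machine can compute $d(n)$ and then
count to $2^{d(n)}$. This includes functions as close to linear as
$n\log\log n$. For powers of $n$ we obtain an exact criterion.

\begin{MainCor}\label{spectrum}
Let $\alpha\geq1$ be real. There is a finitely presented group $G$ with
$\Diam_G\simeq n^\alpha$ if and only if some deterministic algorithm, given an
integer $m\geq1$, computes a rational number within $1/m$ of $\alpha$ in time
$2^{2^{O(m)}}$.
\end{MainCor}

\medskip
These results belong to a line of quantitative refinements of Higman's
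embedding theorem \cite{Higman}. Olshanskii \cite{Ol97} showed that the
embedding can be made undistorted. Birget, Olshanskii, Rips and Sapir
\cite{BORS} proved that a finitely generated group has word problem in NP if
and only if it embeds in a finitely presented group with polynomial Dehn
function, and Wagner \cite{Wagner} has sharpened their bounds. Olshanskii
\cite{Ol12} gave a similar characterisation of PSPACE by means of space
functions. Birget \cite{Birget} compared several filling functions with
complexity classes, and related isodiametric functions to deterministic time in
the direction (3)$\Rightarrow$(1). We know of no earlier converse, even for
linear or polynomial bounds.

The embeddings of \cite{BORS,Wagner} come with isodiametric bounds that are
polynomial in the non-deterministic time of the word problem. Non-deterministic
time $t$ can be simulated in deterministic time $2^{O(t)}$, so the bound in
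Theorem~\ref{thmB} is never worse than $t$ itself, and by (3)$\Rightarrow$(1)
it cannot be improved. Unlike those papers, we obtain no useful bound on area.
By the theorem of Chandra, Kozen and Stockmeyer \cite{CKS}, the condition in
Theorem~\ref{thmA} says that the word problem can be solved in
\emph{alternating space} $O(n^k)$.

As for Theorem~\ref{thmC}, Bridson \cite{Bri99} realised the integer powers of
$n$ as minimal isodiametric functions. Sapir, Birget and Rips \cite{SBR}
realised a large class of functions growing at least as fast as $n^3$. These
include $n^\alpha$ whenever $\alpha\geq3$ can be computed to within $2^{-m}$ in
time $2^{2^{O(m)}}$.

Besides compression words, the proof borrows Higman's rope trick
\cite{Higman}, \cite[IV.7]{LS}, a fibre product of the kind used by Mihailova
\cite{Mihailova}, and the device of computing inside $A_5$, which goes back to
Maurer and Rhodes \cite{MR} and Barrington \cite{Barrington}.


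\section{Isodiametric functions and enforceable relations}

Every finitely generated group will come with a finite generating set. For
direct and free products we take the union of the generating sets of the
factors. We write $\ell(w)$ for the length of a word, $|g|$ or $|g|_G$ for the
word length of $g\in G$, and $\ol g$ for a chosen shortest word representing
$g$. A word is \emph{null-homotopic} if it represents $1$. A finitely generated
subgroup $D\leq G$ is \emph{undistorted} if $|g|_D=O(|g|_G)$ for $g\in D$.
Implied constants may depend on the groups, homomorphisms and machines under
discussion, but not on individual words or elements.

For non-decreasing functions, $f\preceq g$ means that
$f(n)\leq Cg(Cn+C)+Cn+C$ for some $C$ and all $n$, and $f\simeq g$ means
$f\preceq g\preceq f$.

We use Britton's Lemma and the normal form theorem for HNN extensions
\cite[IV.2]{LS}. In particular, two reduced expressions
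$y_0s^{\pm1}y_1\cdots s^{\pm1}y_m$ for the same element have the same sequence
of stable letters, and corresponding terms $y_i$ differ by left and right
multiplication by elements of the associated subgroups.

\begin{defn}
Let $\PP=\langle Y\mid\RR\rangle$ be a presentation with $Y$ finite and $\RR$
possibly infinite. Let $\NN_\rho$ be the subgroup of the free group $F(Y)$
generated by the words
$$xrx^{-1}\qquad(r\in\RR,\ \ \ell(x)+\ell(r)\leq\rho).$$
If $w_1w_2^{-1}\in\NN_\rho$ we write $w_1\sim_\rho w_2$ and say that $w_1=w_2$
holds \emph{at cost} $\rho$ over $\PP$. The \emph{cost} of a null-homotopic
word $w$ is the least $\rho\geq 0$ with $w\in\NN_\rho$. The greatest cost of a
null-homotopic word of length at most $n$ is denoted $\Diam_\PP(n)$. We say
that $\PP$ has \emph{linear diameter} if $\Diam_\PP(n)=O(n)$.
\end{defn}

Three properties follow directly from the definition.
\begin{enumerate}
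\item[(C1)] $\sim_\rho$ is an equivalence relation that includes free equality.
So a chain of equalities, however long, costs no more than its most expensive
step.
\item[(C2)] If $w_1\sim_\rho w_2$ then $xw_1y\sim_{\rho+\ell(x)}xw_2y$. In
particular, an equality used at the front of a word incurs no extra cost.
\item[(C3)] Suppose $\theta$ replaces each generator of $\PP$ by a word of
length at most $C$ in the generators of $\PP'$. Suppose also that $\theta(r)=1$
holds at cost $\rho'$ over $\PP'$ for each $r\in\RR$ of length at most $\rho$.
If $w=1$ holds at cost $\rho$ over $\PP$, then $\theta(w)=1$ holds at cost
$\rho'+C\rho$ over $\PP'$.
\end{enumerate}

\begin{Remark}
For a finite presentation of $G$, the function $\Diam_\PP$ is equivalent to the
one defined by diameters of van~Kampen diagrams; see \cite[\S1]{GR} and
\cite[\S2]{Birget}. By (C3) its class $\Diam_G$ depends only on $G$. Direct and
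free products of two finitely presented groups of linear diameter again have
linear diameter. In a direct product, sort the letters by factor. In a free
product, delete null-homotopic syllables one at a time.
\end{Remark}

\begin{lemma}\label{folding}
In Theorem~\ref{thmB}, condition \textup{(3)} implies condition \textup{(1)}.
\end{lemma}

\begin{proof}
Rewrite an input of length $n$ as a word $w$ of length $O(n)$ in the generators
of $G$. For $\rho=0,1,2,\ldots$ test whether $w\in\NN_\rho$, and accept at the
first success. The generators of $\NN_\rho$ have total length $2^{O(\rho)}$, so
folding \cite{Stallings} carries out this test in time polynomial in
$n+2^\rho$. The machine accepts exactly the null-homotopic inputs, and does so
with $\rho\leq\Diam_G(O(n))$.
\end{proof}

We shall work with subgroups that are badly distorted, or not finitely
generated. The next definition gives a weaker property, which suffices when
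only cost is being measured.

\begin{defn}
Let $K$ be a finitely generated group and $D\leq K$ a subgroup with generating
set $Z$. We call $D$ \emph{linearly connected} with respect to $Z$ if every
$g\in D$ is a product $z_1\cdots z_m$ of elements of $Z^{\pm1}$ such that
$|z_1\cdots z_k|_K=O(|g|_K)$ for all $k$. No bound is placed on $m$. If $D$ is
finitely generated we take $Z$ finite, and then its choice is immaterial. A
homomorphism $\varphi$ from $D$ to a finitely generated group $B$ is
\emph{Lipschitz} if $|\varphi(g)|_B=O(|g|_K)$.
\end{defn}

If $D$ is undistorted, then it is linearly connected and every such $\varphi$
is Lipschitz.

\begin{lemma}\label{hnn}
Let $K$ and $B$ be finitely generated groups. For finitely many indices $j$,
let $D_j\leq K$ be linearly connected with respect to $Z_j$, and let
$\varphi_j:D_j\to B$ be Lipschitz. Form the HNN extension
$$E=\langle K\times B,\ s_j\mid s_j^{-1}gs_j=g\varphi_j(g)\ \ (g\in D_j)\rangle.$$
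Then every element of $E$ of length $n$ has a reduced expression of length
$O(n)$. In particular $K\times B$ is undistorted. Moreover, $E$ has a
presentation of linear diameter whose relations are
\begin{itemize}
\item all null-homotopic words of $K$, and all those of $B$;
\item the commutators of the generators of $K$ with the generators of $B$;
\item $s_j^{-1}\,\ol z\,s_j=\ol z\ \ol{\varphi_j(z)}$ for $z\in Z_j$.
\end{itemize}
\end{lemma}

\begin{proof}
We suppress the index $j$. First we show that for $g\in D$,
\begin{equation}\label{cross}
\ol g\,s\ =\ s\,\ol g\ \ol{\varphi(g)}\qquad\text{at cost }O(|g|).
\end{equation}
Write $g=z_1\cdots z_m$ as in the definition and put $g_k=z_1\cdots z_k$. The
elements $g_k$, $z_k$ and their images under $\varphi$ all have length
$O(|g|)$. Let $\rho$ be a large fixed multiple of $|g|$. If the equality holds
for $g_k$ at cost $\rho$, then with $z=z_{k+1}$ we have
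\begin{equation}\label{chain}
\begin{split}
\ol{g_{k+1}}\,s\ &\sim_\rho\ \ol{g_k}\,\ol z\,s
\ \sim_\rho\ \ol{g_k}\,s\,\ol z\ \ol{\varphi(z)}\\
&\sim_\rho\ s\,\ol{g_k}\ \ol{\varphi(g_k)}\ \ol z\ \ol{\varphi(z)}
\ \sim_\rho\ s\,\ol{g_{k+1}}\ \ol{\varphi(g_{k+1})}.
\end{split}
\end{equation}
The third step uses the induction hypothesis at the front of the word. The
other steps apply relators of length $O(|g|)$ inside words of length $O(|g|)$.
This proves \eqref{cross}.

Now take a word $w$ of length $n$ and remove pinches until none remain. That
is, for a word $y$ without stable letters, replace $s^{-1}ys$ by
$\ol g\,\ol{\varphi(g)}$ if $y$ represents $g\in D$, and replace $sys^{-1}$ by
$\ol g$ if $y$ represents $g\varphi(g)$. At every stage the current word is
obtained from $w$ by replacing some disjoint subwords $w'$ by words $\ol g$ or
$\ol g\,\ol{\varphi(g)}$ equal to them in $E$. The retraction $E\to K$ that
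kills $B$ and the stable letters sends $w'$ to $g$, so $|g|\leq\ell(w')$.
Hence all the intermediate words have length $O(n)$, which gives the first
assertion.

Each replacement costs $O(n)$: sort the letters of $y$, apply one relator of
$K$ and one of $B$, and use \eqref{cross}. If $w$ is null-homotopic, Britton's
Lemma shows that we end with a null-homotopic word of $K\times B$, and this too
costs $O(n)$.
\end{proof}

In the group $E$, a relation of $D_j$ forces its image under $\varphi_j$ to
hold in $B$. This is the rope trick. We use it to impose infinitely many
relations by means of finitely many.

\begin{defn}\label{enforce}
Let $H$ be a group with finite generating set $Y$. An \emph{attachment} to $H$
is a triple $(A,D,\varphi)$ in which $A$ is a finitely presented group of
linear diameter, $D\leq A$ is finitely generated and linearly connected, and
$\varphi:D\to H$ is Lipschitz.

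Given finitely many attachments $(A_j,D_j,\varphi_j)$ and a finite set $\RR_0$
of null-homotopic words of $H$, form a finite presentation $\QQ$ as follows.
Its generators are $Y$, the generators of the $A_j$, and letters $s_j$. Its
relations are $\RR_0$, a finite set of defining relations for $\prod A_j$, the
commutators of $Y$ with the generators of the $A_j$, and the equations
$s_j^{-1}zs_j=z\varphi_j(z)$ for $z$ in a finite generating set of $D_j$. In
these equations any fixed words may be used for $z$ and $\varphi_j(z)$.

A set $\RR$ of null-homotopic words of $H$ is \emph{enforceable} if, over some
such $\QQ$, each equality $r=1$ with $r\in\RR$ holds at cost $O(\ell(r))$.
\end{defn}

Finite sets are enforceable, and so are finite unions of enforceable sets. By
(C3), a set is enforceable if its members follow from an enforceable set at
cost linear in their lengths. We use these facts without comment.

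\begin{prop}\label{rope}
Let $\PP=\langle Y\mid\RR\rangle$ be a presentation of $H$ with $\RR$
enforceable. Then $H$ is an undistorted subgroup of a finitely presented group
$G$ with $\Diam_G\preceq\Diam_\PP$.
\end{prop}

\begin{proof}
Choose $\QQ$ as in the definition. Let $G$ be the group $E$ of Lemma~\ref{hnn}
with $K=\prod A_j$ and $B=H$. Then $H$ is undistorted in $G$, and the relations
of $\QQ$ hold in $G$. Conversely, by (C3), every relator of length at most $n$
in the presentation of Lemma~\ref{hnn} holds over $\QQ$ at cost
$O(n+\Diam_\PP(n))$. So $\QQ$ presents $G$, and a second use of (C3) gives the
bound.
\end{proof}

The next lemma is our basic supply of enforceable relations. When a
homomorphism is applied to a word, we mean that a fixed non-empty word is
substituted for each generator.

\begin{lemma}\label{law}
Let $\Lambda$ be a finitely presented group of linear diameter and $\Lambda_1$
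a finitely generated, linearly connected subgroup. Let $H$ be finitely
generated. Suppose $x\in H$ and the homomorphisms $\alpha,\beta:\Lambda\to H$
satisfy $\alpha(g)x\alpha(g)^{-1}=\beta(g)x\beta(g)^{-1}$ for all
$g\in\Lambda_1$. Then the relations
$$\alpha(\ol g)\,\ol x\,\alpha(\ol g)^{-1}
=\beta(\ol g)\,\ol x\,\beta(\ol g)^{-1}\qquad(g\in\Lambda_1)$$
are enforceable. Here $\ol g$ is a shortest word in the generators of
$\Lambda$.
\end{lemma}

\begin{proof}
Let $g\mapsto g'$ be an isomorphism onto a copy $\Lambda'$ of $\Lambda$, and
put
$$A=(\Lambda*\langle a\rangle)\times(\Lambda*\Lambda').$$
This group is finitely presented and has linear diameter. Define homomorphisms
$\iota_1,\psi_1$ on $\Lambda*\langle a\rangle$ and $\iota_2,\psi_2$ on
$\Lambda*\Lambda'$, with $\iota_i$ taking values in $A$ and $\psi_i$ in $H$, by
\begin{align*}
\iota_1(g)=\iota_2(g)&=(g,g), & \iota_1(a)&=(a,1), & \iota_2(g')&=(g,g'),\\
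\psi_1(g)=\psi_2(g)&=\alpha(g), & \psi_1(a)&=x, & \psi_2(g')&=\beta(g).
\end{align*}
Let $D$ be generated by $\iota_1(\Lambda_1*\langle a\rangle)$ and
$\iota_2(\Lambda_1*\Lambda_1')$. Let $L_1$ be the subgroup of
$\Lambda*\langle a\rangle$ with free basis $\{gag^{-1}\mid g\in\Lambda_1\}$.
Then $\iota_1(L_1)=L_1\times1$ and
$$D=\iota_1(L_1)\rtimes\iota_2(\Lambda_1*\Lambda_1').$$
For $h\in\Lambda_1$, both $\iota_2(h)$ and $\iota_2(h')$ act on $L_1$ as
conjugation by $h$. By hypothesis, both $\psi_2(h)$ and $\psi_2(h')$ conjugate
$\psi_1(gag^{-1})$ to $\psi_1(hgag^{-1}h^{-1})$. Hence
$\varphi(\iota_1(l)\iota_2(m))=\psi_1(l)\psi_2(m)$ defines a homomorphism
$D\to H$.

If $y=\iota_1(l)\iota_2(m)$ then $m$ is the second coordinate of $y$, so
$|m|\leq|y|$ and $|l|\leq2|y|$. Thus $\varphi$ is Lipschitz. The subgroups
$\Lambda_1*\langle a\rangle$ and $\Lambda_1*\Lambda_1'$ are linearly connected
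in the two factors of $A$, as one sees by traversing a normal form syllable by
syllable. The same two inequalities therefore show that $D$ is linearly
connected. So $(A,D,\varphi)$ is an attachment.

Form $\QQ$ from it, generating $D$ by $\iota_1(a)$ and the elements
$\iota_2(z),\iota_2(z')$ for $z$ in a finite generating set of $\Lambda_1$.
Represent their images by $\ol x$, $\alpha(\ol z)$ and $\beta(\ol z)$. Let
$\RR_0$ consist of the images under $\alpha$ and $\beta$ of the defining
relators of $\Lambda$. By (C3), the images under $\alpha$ and $\beta$ of all
null-homotopic words of $\Lambda$ then have linear cost over $\QQ$. These are
the only relations of $H$ needed to run the induction \eqref{chain} along a
path from $1$ to $g$ in $\Lambda_1$. Consequently
$$s^{-1}\iota_2(\ol g)s=\iota_2(\ol g)\,\alpha(\ol g)\quad\text{and}\quad
s^{-1}\iota_2(\ol g')s=\iota_2(\ol g')\,\beta(\ol g)$$
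hold over $\QQ$ at cost $O(|g|)$ for $g\in\Lambda_1$. The equality
$$\iota_2(\ol g)\,\iota_1(a)\,\iota_2(\ol g)^{-1}
=\iota_2(\ol g')\,\iota_1(a)\,\iota_2(\ol g')^{-1}$$
is true in $A$, so it costs $O(1+|g|)$. Conjugate it by $s$, separate the
letters of $A$ from those of $H$, and cancel the former. This gives the
required relation at cost $O(1+|g|)$.
\end{proof}


\section{Proof of Theorem~\ref{thmB}}

Write $\Gamma=F/N$, where $F$ is free on $X=\{x_1,\ldots,x_r\}$. We begin with
a proposition and a corollary about compression words, which will serve as
addresses. Let $\norm v$ be the maximum norm of a vector, and put
$\lg v=\log_2(2+\norm v)$.

Let $x_k$ act on $\Z^2$ by the matrix $P^kQP^k$, where
$$P=\begin{pmatrix}1&3\\0&1\end{pmatrix},\qquad
Q=\begin{pmatrix}1&0\\3&1\end{pmatrix}.$$
A reduced word of length $n\geq1$ acts as an alternating product of $2n+1$
non-trivial powers of $P$ and $Q$. If $|m_2|\geq|m_1|$, a non-trivial power of
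$P$ sends $(m_1,m_2)$ to a vector $(m_1^*,m_2)$ with $|m_1^*|\geq2|m_2|$, and
the symmetric statement holds for $Q$. Starting from $(1,1)$, each factor
therefore at least doubles the norm. So the map $w\mapsto w\cdot(1,1)$ is
injective on $F$, and
\begin{equation}\label{orbit}
2^{|w|}\ \leq\ \norm{w\cdot(1,1)}\ \leq\ 2^{O(|w|)}.
\end{equation}

Let $F$ act on $\Z^4$ in this way on the first two coordinates and trivially on
the last two. Let $u$ act as multiplication by $2$. Define
$$\Lambda=\Z[\tfrac12]^4\rtimes(F\times\langle u\rangle),\qquad
\Lambda_0=\Z^4\rtimes F\ \leq\ \Lambda.$$
We write elements of $\Lambda_0$ as pairs, so that
$(v,w)(v^*,w^*)=(v+w\cdot v^*,ww^*)$, and we identify $v$ with $(v,1)$. Let
$t_1,\ldots,t_4$ be the standard basis of $\Z^4$, and let $t^v$ be the word
$t_1^{v_1}\cdots t_4^{v_4}$. The group $\Lambda$ is generated by the $t_i$, $u$
and $X$. Let $\PP_\Lambda$ be the presentation with these generators and the
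relations
$$[t_i,t_j]=1,\qquad ut_iu^{-1}=t_i^2,\qquad xt_ix^{-1}=t^{x\cdot t_i},\qquad
[u,x]=1\qquad(x\in X).$$

For $v\in\Z^4$, let $v^\flat$ be obtained from $v/2$ by rounding each
coordinate towards zero. The \emph{compression word} $\wt v$ is empty for
$v=0$, and otherwise is
$$\wt v\ =\ u\,\wt{v^\flat}\,u^{-1}\,t^{\,v-2v^\flat}.$$
This formula is a free equality for $v=0$ too. The word $\wt v$ represents $v$
in $\Lambda$, and it has length at most $6k$ when $\norm v<2^k$. The next
statement is the binary counterpart of the compression proposition of
\cite[\S3]{GHR}.

\begin{prop}\label{counter}
For $v\in\Z^4$ and $\varepsilon\in\{-1,0,1\}^4$, the equality
$\wt v\,t^\varepsilon=\wt{v+\varepsilon}$ holds over $\PP_\Lambda$ at cost
$O(\lg v)$.
\end{prop}

\begin{proof}
We show by induction on $k$ that the cost is at most $Ck$ whenever $\norm v$
and $\norm{v+\varepsilon}$ are less than $2^k$. If $k=0$ then
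$v=\varepsilon=0$. For $k\geq1$ consider the old last digit, the new last digit
and the carry:
$$\delta=v-2v^\flat,\qquad \delta^*=v+\varepsilon-2(v+\varepsilon)^\flat,\qquad
\eta=(v+\varepsilon)^\flat-v^\flat.$$
All three lie in $\{-1,0,1\}^4$, and $\delta+\varepsilon=2\eta+\delta^*$. So
$u^{-1}t^\delta t^\varepsilon=t^\eta u^{-1}t^{\delta^*}$ is one of finitely
many consequences of the relations, and its cost is at most a constant $C_0$.
Now
$$\wt v\,t^\varepsilon
=u\,\wt{v^\flat}\,u^{-1}t^\delta t^\varepsilon
=u\,\wt{v^\flat}\,t^\eta\,u^{-1}t^{\delta^*}
=u\,\wt{(v+\varepsilon)^\flat}\,u^{-1}t^{\delta^*}
=\wt{v+\varepsilon}.$$
The outer equalities are free. The second costs at most $C_0+6k$, and by
induction the third costs at most $1+C(k-1)$. Thus $C=C_0+6$ suffices.
\end{proof}

Linear diameter bounds for similar semidirect products are known from combings
\cite{Bri93,Ger93}. Compression words give a direct proof.

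\begin{cor}\label{Lambda}
$\PP_\Lambda$ is a presentation of $\Lambda$ of linear diameter. For
$g=(v,w)\in\Lambda_0$, the quantities $1+|g|_\Lambda$ and $\lg v+|w|$ agree up
to a multiplicative constant. Every subgroup $Z_0\leq\Z^4$ is linearly
connected in $\Lambda$, and so is $Z_0\rtimes F$ if $Z_0$ is $F$-invariant.
\end{cor}

\begin{proof}
We first show that
\begin{align}
\wt{v^*}\ \wt v&=\wt{v^*+v}&&\text{at cost }O(\lg v^*+\lg v),\label{add}\\
y\,\wt v&=\wt{y\cdot v}\ y&&\text{at cost }O(\lg v),\text{ for }
y\in X^{\pm1}\cup\{u\}.\label{conj}
\end{align}
Count from $0$ to $v$ along a monotone lattice path. At a step from $v_0$ to
$v_0+\varepsilon$, Proposition~\ref{counter} gives
\begin{gather*}
\wt{v^*}\ \wt{v_0+\varepsilon}=\wt{v^*}\,\wt{v_0}\,t^\varepsilon
=\wt{v^*+v_0}\ t^\varepsilon=\wt{v^*+v_0+\varepsilon},\\
y\,\wt{v_0+\varepsilon}=y\,\wt{v_0}\,t^\varepsilon
=\wt{y\cdot v_0}\ y\,t^\varepsilon
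=\wt{y\cdot v_0}\ t^{y\cdot\varepsilon}y
=\wt{y\cdot(v_0+\varepsilon)}\ y.
\end{gather*}
In each line the result for $v_0$ is used at the front of the word, so the cost
does not accumulate. This proves \eqref{add} and \eqref{conj}.

An element of $\Lambda$ of length $n$ has translation part of norm $2^{O(n)}$.
Let $z$ be a word of length $n$, and $z_k$ its prefix of length $k$. We claim
that $u^nz_k$ is equal, at cost $O(n)$, to a word $\wt v\,w\,u^j$ in which
$v\in\Z^4$, $w$ is a word on $X$ of length at most $k$, and $|j-n|\leq k$. In
particular $j\geq0$. If the next letter is $u^{\pm1}$, adjust $j$. If it is in
$X^{\pm1}$, commute it past $u^j$. If it is $t_i^{\pm1}$, it is freely equal to
a compression word; move this to the left past $wu^j$ by \eqref{conj} and
absorb it by \eqref{add}. All the vectors involved have norm $2^{O(n)}$, so the
claim follows. If $z=1$ in $\Lambda$, then at the end $v=0$, $j=n$ and $w$ is
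freely trivial. Hence $z=1$ holds over $\PP_\Lambda$ at cost $O(n)$.

The length estimate follows from the bound on translation parts and the bound
on $\ell(\wt v)$. For the last assertion, use a basis of $Z_0$ to walk from $0$
to $v\in Z_0$ through points of norm $O(\norm v)$, and then spell out $w$.
\end{proof}

We next describe a group in which the value of a function at an address is
represented by a word about as long as that address. Let $B$ be a finitely
generated group and $\FF$ a finite set of functions $\Lambda_0\to B$. Put
$$K=\Lambda*F(a_f\mid f\in\FF),$$
a finitely presented group of linear diameter. The elements $ga_fg^{-1}$, for
$g\in\Lambda_0$ and $f\in\FF$, freely generate a subgroup $L\leq K$ that is
normalised by $\Lambda_0$. Define $\varphi:L\to B$ by
$\varphi(ga_fg^{-1})=f(g)$, and let
\begin{equation}\label{H}
H=\langle K\times B,\ p\mid p^{-1}lp=l\varphi(l)\ \ (l\in L)\rangle.
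\end{equation}
If a word $z$ in the generators of $K$ represents $l\in L$, then the word
$e(z)=z^{-1}p^{-1}zp$ represents $\varphi(l)$ in $H$. In particular
$$e_f(g)\ :=\ e(\ol g\,a_f\,\ol g^{\,-1})$$
is a word of length $4|g|_\Lambda+4$ that represents $f(g)$.

By the normal form for free products, each $l\in L$ can be written
\begin{equation}\label{nf}
l=g_0\,a_{f_1}^{\pm1}\,g_1\cdots a_{f_n}^{\pm1}\,g_n
=\prod_{k=1}^n h_k\,a_{f_k}^{\pm1}\,h_k^{-1},\qquad h_k=g_0\cdots g_{k-1},
\end{equation}
with $g_k\in\Lambda_0$, $g_0\cdots g_n=1$ and $n+\sum|g_k|_\Lambda=|l|_K$. The
partial products on the right have length at most $2|l|$. So $L$ is linearly
connected with respect to its basis.

\begin{prop}\label{table}
Suppose $\varphi$ is Lipschitz. The following families of relations are
enforceable in $H$.
\begin{enumerate}
\item[\textup{(i)}] The relations
$e_f(g)=\pi(\ol g)\,\ol b\,\pi(\ol g)^{-1}$ for $g\in\Lambda_0$, if $f\in\FF$
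has the form $f(g)=\pi(g)b\pi(g)^{-1}$ for some $b\in B$ and some homomorphism
$\pi:\Lambda\to B$. In particular, the relations $e_f(g)=\ol b$ if $f$ is the
constant function $b$.
\item[\textup{(ii)}] The relations
$$W\bigl(e_{f_1}(gh_1),\ldots,e_{f_k}(gh_k)\bigr)=1\qquad(g\in\Lambda_1),$$
provided that they are true in $H$. Here $f_i\in\FF$ and $h_i\in\Lambda_0$ are
fixed, $\Lambda_1\leq\Lambda_0$ is finitely generated and linearly connected in
$\Lambda$, and $W$ is a fixed word in $k$ variables and the values of the
constant functions in $\FF$.
\end{enumerate}
\end{prop}

\begin{proof}
We first arrange for $e$ to behave as a homomorphism at linear cost. Let $K'$
be a copy of $K$, with copies of elements marked by primes, and put
$$V=\langle K\times K',\ p\mid p^{-1}lp=ll'\ \ (l\in L)\rangle.$$
Lemma~\ref{hnn} gives $V$ a presentation of linear diameter, and its relations
are enforceable in $V$. For the relations of $K$ and $K'$, this is because $K$
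is finitely presented and has linear diameter. For those involving $p$, apply
Lemma~\ref{law} to $\Lambda_0$ with $\alpha(g)=p^{-1}gp$, $\beta(g)=gg'$ and
$x=p^{-1}a_fp=a_fa_f'$. By Proposition~\ref{rope}, $V$ is undistorted in a
finitely presented group $A$ of linear diameter.

Let $U=\langle K,p\rangle\leq V$. It contains $l'=l^{-1}p^{-1}lp$ for each
$l\in L$, and so it contains $K\times L'$. Both associated subgroups of $V$ lie
in $K\times L'$. By Britton's Lemma, $U$ is the HNN extension of $K\times L'$
over those subgroups. There is therefore a homomorphism $\psi:U\to H$ that
fixes $K$ and $p$ and sends $l'$ to $\varphi(l)$.

The subgroup $U$ is undistorted in $V$. Indeed, by Lemma~\ref{hnn} an element
$y\in U$ has a reduced expression $y_0p^{\pm1}y_1\cdots p^{\pm1}y_m$ in $V$ of
length $O(|y|_V)$. Comparison with a reduced expression in $U$ shows that each
$y_i$ lies in $K\times L'$. So $y_i=kl'=k\,l^{-1}p^{-1}lp$ with $k\in K$ and
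$l\in L$, and $y_i$ has length at most $2|y_i|_{K\times K'}+2$ in $U$.

Thus $(A,U,\psi)$ is an attachment to $H$. Let $z$ be a word in the generators
of $U\leq A$, and $\hat z$ the same word in the generators of $H$. Over the
corresponding presentation $\QQ$, the equality $s^{-1}zs=z\hat z$ costs
$O(\ell(z))$. If $z$ is null-homotopic in $V$ then $z=1$ costs $O(\ell(z))$,
and hence so does $\hat z=1$. We have shown:
\begin{itemize}
\item[$(*)$] the words in $p$ and the generators of $K$ that are null-homotopic
in $V$ form an enforceable set in $H$.
\end{itemize}

Now suppose that $l\in L$ and a homomorphism $\pi:\Lambda\to B$ satisfy
$\varphi(glg^{-1})=\pi(g)\varphi(l)\pi(g)^{-1}$ for all $g\in\Lambda_1$. Then
Lemma~\ref{law} applies in $H$ with $\alpha(g)=p^{-1}gp$, $\beta(g)=g\pi(g)$
and $x=p^{-1}lp=l\varphi(l)$. It shows that the relations
\begin{equation}\label{equiv}
e(\ol g\,\ol l\,\ol g^{\,-1})=\pi(\ol g)\,\ol{\varphi(l)}\,\pi(\ol g)^{-1}
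\qquad(g\in\Lambda_1)
\end{equation}
are enforceable. Taking $l=a_f$ and $\Lambda_1=\Lambda_0$ gives (i).

For (ii), part (i) lets us replace each constant in $W$ by a word $e_f(g)$, so
we may assume there are no constants. Take $\pi$ trivial and
$$l=W(h_1a_{f_1}h_1^{-1},\ldots,h_ka_{f_k}h_k^{-1}).$$
By hypothesis $\varphi(glg^{-1})=1$ for $g\in\Lambda_1$, so by \eqref{equiv}
the relations $e(\ol g\,\ol l\,\ol g^{\,-1})=1$ are enforceable. In $V$, the
words $e(\ol g\,\ol l\,\ol g^{\,-1})$ and
$W(e_{f_1}(gh_1),\ldots,e_{f_k}(gh_k))$ both represent $(glg^{-1})'$. Now
apply $(*)$.
\end{proof}

We now choose $B$ and prove three technical lemmas. Let $S=A_5$ act by
permuting coordinates on the group $M$ of vectors in $(\Z/3)^5$ with sum zero.
Put
$$c=(1\,2)(3\,4)\in S,\qquad b=(1,-1,0,0,0)\in M.$$
Then $c$ inverts $b$, and the $S$-orbit of $b$ generates $M$. Define
$$B=\Bigl(\bigoplus_{\Gamma}M\Bigr)\rtimes(F\times S),$$
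where $F$ permutes the summands by left multiplication on $\Gamma=F/N$, and $S$
acts on all the summands at once. We write $B$ multiplicatively and identify
$M$ with the summand at $1\in\Gamma$. As generating set we take $X\cup M\cup S$.
The \emph{position} of an $M$-letter in a word is the element of $\Gamma$ spelt
by the $X$-letters that precede it. The letter contributes only to the summand
at its position.

\begin{lemma}\label{wreath}
The group $B$ has a presentation of linear diameter with the following
relations.
\begin{enumerate}
\item[\textup{(B0)}] The multiplication tables of $M$ and $S$, the action of
$S$ on $M$, and the commutators of $S$ with $X$.
\item[\textup{(B1)}] $[\,\ol w\,m\,\ol w^{\,-1},\,m^*\,]=1$ for $w\in F$ and
$m,m^*\in M$.
\item[\textup{(B2)}] $\ol w\,m\,\ol w^{\,-1}=m$ for $w\in N$ and $m\in M$.
\end{enumerate}
\end{lemma}

\begin{proof}
These relations hold in $B$. Take a null-homotopic word of length $n$. Using
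(B0), move its $S$-letters to the end, where their product is trivial, and
delete them. Suppose two $M$-letters have the same position. Then there is a
subword $mzm^*$ in which the $X$-letters of $z$ spell an element of $N$. Let
$z_k$ be the prefix of $z$ of length $k$, and $w_k$ the word formed by its
$X$-letters. Move $m$ across $z$ one letter at a time, so that at stage $k$ the
subword $mz_k$ has become $z_k\,w_k^{-1}mw_k$. Each step is a free equality or
an application of (B1). At the end apply (B2), and merge $mm^*$ into one
letter. This shortens the word at cost $O(n)$. When no two $M$-letters share a
position, they are all trivial, and the remaining word on $X$ is freely
trivial.
\end{proof}

\begin{lemma}\label{descent}
If $B$ is an undistorted subgroup of a finitely presented group $G_1$, then
$\Gamma$ is an undistorted subgroup of a finitely presented group $G$ with
$\Diam_G\preceq\Diam_{G_1}$.
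\end{lemma}

\begin{proof}
The subgroup $F$ is a retract of $B$, so $F$ and $J=b^{-1}Fb$ are undistorted
in $G_1$. Suppose $w\in F\smallsetminus N$ and $y\in JwJ$. Then
$byb^{-1}=w_1bwb^{-1}w_2$ for some $w_1,w_2\in F$. This element has non-trivial
entries in the two summands indexed by $w_1N$ and $w_1wN$. Any word
representing it has $M$-letters in both positions, and these are at distance
$|w|_\Gamma$ in $\Gamma$. Therefore
\begin{equation}\label{coset}
|w|_\Gamma\leq|y|_B+2\qquad(w\in F,\ y\in JwJ).
\end{equation}
The case $y=w$ also shows that $w\notin J$ when $w\notin N$. Since $N$ commutes
with $b$, we have $F\cap J=N$.

Let $G_2=\langle G_1,q\mid[q,J]=1\rangle$. This group is finitely presented. By
(C3) and Lemma~\ref{hnn}, applied with trivial second factor,
$\Diam_{G_2}\preceq\Diam_{G_1}$. By Britton's Lemma the subgroup
$D=\langle F,q^{-1}Fq\rangle$ is the amalgam $F*_N q^{-1}Fq$. So there is a
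homomorphism $\psi:D\to\Gamma$ that is the quotient map on $F$ and is trivial
on $q^{-1}Fq$.

We claim that $D$ is undistorted in $G_2$. Write $g\in D$ as
$$g=w_0\,q^{-1}w_1q\,w_2\cdots q^{-1}w_{2k-1}q\,w_{2k}$$
with $w_i\in F$, and with $w_i\notin N$ for $0<i<2k$. This expression is
reduced in $G_2$. As $N$ is normal in $F$ and commutes with $q$, we can push
elements of $N$ to the right and so assume that $|w_i|_F=|w_i|_\Gamma$ for
$i<2k$. A shortest word for $g$ in $G_2$ is also reduced, because removing a
pinch just deletes two letters. It therefore has the form
$y_0q^{-1}y_1q\cdots qy_{2k}$ with $y_i\in Jw_iJ$. Since $B$ is undistorted in
$G_1$, inequality \eqref{coset} gives $\sum_{i<2k}|w_i|_F=O(|g|_{G_2})$. Killing
$q$ gives $w_0\cdots w_{2k}=y_0\cdots y_{2k}$ in $G_1$, so
$|w_{2k}|_F=O(|g|_{G_2})$ as well. This proves the claim.

Lemma~\ref{hnn} now applies to
$$G=\langle G_2\times\Gamma,\ s\mid s^{-1}gs=g\psi(g)\ \ (g\in D)\rangle,$$
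and shows that $\Gamma$ is undistorted in $G$. Write $\hat x$ for the generator
of $\Gamma$ corresponding to $x\in X$. Consider the finite presentation made up
of defining relations for $G_2$, the commutators of the $\hat x$ with the
generators of $G_2$, and
$$s^{-1}xs=x\hat x,\qquad[s,q^{-1}xq]=1\qquad(x\in X).$$
Let $w$ be a word on $X$ of length $n$ that represents an element of $N$. Then
$w=q^{-1}wq$ in $G_2$, so over this presentation
$$w\hat w=s^{-1}ws=s^{-1}q^{-1}wqs=q^{-1}wq=w$$
at cost $O(n)+\Diam_{G_2}(2n+2)$. The relation $\hat w=1$ of $\Gamma$ follows
with a bound of the same form. By Lemma~\ref{hnn} and (C3), we have a finite
presentation of $G$ and $\Diam_G\preceq\Diam_{G_2}$.
\end{proof}

Maurer and Rhodes \cite{MR} proved that, for a finite non-abelian simple group
$S$, every function $S^k\to S$ is given by a word in $k$ variables and
constants from $S$. We need a word that switches a relation on or off.

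\begin{lemma}\label{gate}
There is a word $W_0(x,y)$ with constants from $S$ such that $W_0(x,c)=x$ in
the free product $S*\langle x\rangle$, and $W_0(\sigma,1)=1$ in $S$ for all
$\sigma\in S$.
\end{lemma}

\begin{proof}
The functions $S\to S$ form a direct power of $S$ under pointwise
multiplication. The constant function $c$ is non-trivial in every coordinate,
so its normal closure is the whole group. Since $c^2=1$, the function
$\sigma\mapsto\sigma^{-1}$ is a product of conjugates of it. By the
Maurer--Rhodes theorem the conjugating functions are given by words $w_i(x)$.
Take $W_0(x,y)=x\prod_i w_i(x)\,yc\,w_i(x)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
In view of Lemma~\ref{folding}, it remains to prove (1)$\Rightarrow$(2). Let
$\MM$ accept the word problem of $\Gamma$ with time function $T$. We shall
choose $\FF$ so that $\varphi$ is Lipschitz and the group $H$ of \eqref{H} has
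a presentation $\PP$ with enforceable relations and $\Diam_\PP\preceq\log T$.
This is enough. By Lemma~\ref{hnn}, $B$ is undistorted in $H$. By
Proposition~\ref{rope}, $H$ is undistorted in a finitely presented group $G_1$
with $\Diam_{G_1}\preceq\log T$. Lemma~\ref{descent} then gives (2).

\medskip\noindent\emph{The machine.}
Let $\MM^*$ be a deterministic machine with a single two-way infinite tape that
behaves as follows. An input $(v_1,v_2)\in\Z^2$ is presented by placing three
distinguishable marks on the cells $0$, $v_1$ and $v_2$ of a blank tape, with
the head at $0$. These cells may coincide. The machine locates the marks. It
then searches the reduced words $w$ with $2^{|w|}\leq\norm{(v_1,v_2)}$ for one
with $w\cdot(1,1)=(v_1,v_2)$. This takes time polynomial in
$2+\norm{(v_1,v_2)}$. If it finds such a $w$, it simulates $\MM$ on $w$, and it
accepts if and only if $\MM$ does. Otherwise it rejects. We regard a halted
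configuration as repeating for ever. By \eqref{orbit} and the injectivity noted
there, $\MM^*$ accepts $w\cdot(1,1)$ if and only if $w\in N$, and in that case
it does so within
\begin{equation}\label{time}
\bigl(2^{|w|}+T(|w|)\bigr)^{O(1)}\quad\text{steps}.
\end{equation}

The \emph{content} of a cell is its symbol, together with the state of the
machine if the head is there. Encode the finitely many possible contents by
distinct elements of $S^\nu$, for a suitable $\nu$. For $v\in\Z^4$ with
$v_4\geq0$, let
$$\tau(v)=(\tau_1(v),\ldots,\tau_\nu(v))$$
encode the content of cell $v_3$ at time $v_4$ in the computation on input
$(v_1,v_2)$. For $v_4<0$ let $\tau(v)$ encode a blank cell.

\medskip\noindent\emph{The functions.}
For a statement $\Xi$, let $\tv\Xi$ be $c$ if $\Xi$ is true and $1$ if it is
false. Put $\mu_i(v)=v_i$ for $1\leq i\leq4$, and put $\mu_5(v)=v_3-v_1$ and
$\mu_6(v)=v_3-v_2$. Let $\FF_0$ consist of the following functions
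$\Z^4\to S$:
\begin{itemize}
\item $\theta_i(v)=\tv{\mu_i(v)\geq0}$ for $1\leq i\leq6$;
\item the three \emph{guards} $\tv{v_4<0}$, $\tv{v_4=0}$ and $\tv{v_4>0}$;
\item $\tau_1,\ldots,\tau_\nu$;
\item $\chi(v)=\tv{\tau(v)\text{ shows the accepting state}}$.
\end{itemize}
Extend them to $\Lambda_0$ by $f(v,w)=f(v)$. Let $\pi:\Lambda\to F\leq B$ be
the projection, and put $\lambda(g)=\pi(g)b\pi(g)^{-1}$. Let $\FF$ consist of
$\FF_0$, $\lambda$, and the constant functions with values in $S\cup\{b\}$.

To see that $\varphi$ is Lipschitz, write $l\in L$ as in \eqref{nf}. Then
$\varphi(l)=\prod f_k(h_k)^{\pm1}$ lies in $(\bigoplus M)\rtimes S$, and its
non-trivial entries are indexed by images of $1,\pi(h_1),\ldots,\pi(h_n)$. So
$$\varphi(l)=m_0\,\pi(g_0)\,m_1\,\pi(g_1)\cdots m_n\,\pi(g_n)\,\sigma$$
for some $m_k\in M$ and $\sigma\in S$. Hence $|\varphi(l)|\leq|l|+2$.

\medskip\noindent\emph{The rules.}
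By a \emph{rule} we mean an identity
\begin{equation}\label{rule}
f(v)=\Phi\bigl(f_1(v+h_1),\ldots,f_k(v+h_k)\bigr)
\end{equation}
that holds for all $v$ in a specified coset of a subgroup of $\Z^4$. Here
$f,f_i\in\FF_0$, $h_i\in\Z^4$, and $\Phi:S^k\to S$ is any function, with $k=0$
allowed. In a \emph{guarded rule} we also specify a guard $\kappa$, and require
\eqref{rule} only where $\kappa(v)=c$. We use the following finite list. The
coset is $\Z^4$ unless stated otherwise.
\begin{enumerate}
\item[(a)] $\theta_i(v)=\theta_i(v\pm h)$, for $h$ in a fixed basis of
$\ker\mu_i$.
\item[(b)] For $i\neq4$, $\theta_i(v)=\theta_4(v)$ on $\Z v^{(i)}$, where
$v^{(i)}$ is a fixed vector with $\mu_i(v^{(i)})=\mu_4(v^{(i)})=1$.
\item[(c)] $\theta_4(v)=\theta_3(v)$ on $\{(0,0,j,2j)\mid j\in\Z\}$ and on
$\{(0,0,j,2j+1)\mid j\in\Z\}$.
\item[(d)] $\theta_4(v)=c$ on $\{0\}$, and $\theta_4(v)=1$ on $\{-t_4\}$.
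\item[(e)] Each guard is a function of $\theta_4(v)$ and $\theta_4(v-t_4)$.
\item[(f)] With guard $\tv{v_4<0}$, each $\tau_i(v)$ is a constant.
\item[(g)] With guard $\tv{v_4=0}$, each $\tau_i(v)$ is a function of
$\theta_j(v)$ and $\theta_j(v-t_3)$ for $j=3,5,6$. (These values say whether
$v_3$ equals $0$, $v_1$ or $v_2$.)
\item[(h)] With guard $\tv{v_4>0}$, each $\tau_i(v)$ is a function of
$\tau(v-t_4)$ and $\tau(v-t_4\pm t_3)$.
\item[(i)] $\chi(v)$ is a function of $\tau(v)$.
\end{enumerate}

\medskip\noindent\emph{The presentation.}
For each rule, express $\Phi$ by a word $W$ with constants from $S$, and put
$W[v]=W(e_{f_1}(v+h_1),\ldots,e_{f_k}(v+h_k))$. Let $h_0=(1,1,0,0)$ and
$\Lambda_1=\langle t_3,t_4\rangle\times F$. The presentation $\PP$ has the
generators of $H$ and the following relations.
\begin{enumerate}
\item[(R1)] A finite set of defining relations for $K$, the relations (B0) and
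(B1), and the commutators of the generators of $K$ with those of $B$.
\item[(R2)] The relations of Proposition~\ref{table}(i) for $\lambda$ and for
the constant functions.
\item[(R3)] $e_f(gx)=e_f(g)$ for $f\in\FF_0$, $x\in X$ and $g\in\Lambda_0$.
\item[(R4)] For each rule and each $v$ in its coset, the relation $e_f(v)=W[v]$
if the rule has no guard, and the relation
$W_0\bigl(e_f(v)W[v]^{-1},\,e_\kappa(v)\bigr)=1$ if it has guard $\kappa$.
\item[(R5)] $[\,e_\lambda(g)\,b^{-1},\ e_\chi(gh_0)\,]=1$ for $g\in\Lambda_1$.
\end{enumerate}
All of these are true in $H$. For guarded rules this follows from
Lemma~\ref{gate}. For (R5), let $g=((0,0,i,j),w)$. The translation part of
$gh_0$ is $(w\cdot(1,1),i,j)$. Either $\chi(gh_0)=1$, or else $\MM^*$ accepts
$w\cdot(1,1)$, in which case $w\in N$ and $\lambda(g)=b$.

The relations are also enforceable. For (B1), apply Lemma~\ref{law} to the free
group $F$ with $\alpha(w)=w$, $\beta(w)=m^*w(m^*)^{-1}$ and $x=m$. The rest of
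(R1) is finite. Proposition~\ref{table} covers (R2)--(R5), since the subgroups
involved are linearly connected by Corollary~\ref{Lambda}. From now on costs
are measured over $\PP$.

\medskip\noindent\emph{Evaluating the table.}
For $f\in\FF_0$ and $v\in\Z^4$, say that $f(v)$ is \emph{known at cost} $\rho$
if
$$\sigma\,e_f(v)\ \sim_\rho\ (\sigma f(v))\qquad\text{for every }\sigma\in S,$$
where the right-hand side is a single letter of $S$. Applying this with
$\sigma f(v)^{-1}$ in place of $\sigma$, and multiplying on the right by
$e_f(v)^{-1}$, we then also have
$\sigma\,e_f(v)^{-1}\sim_\rho(\sigma f(v)^{-1})$.

\begin{claim}
There is a constant $C$ with the following property. Suppose that one of the
rules applies at $v$, that $\rho\geq C\lg v$, and that its inputs $f_i(v+h_i)$
are known at cost $\rho$. If the rule has a guard $\kappa$, suppose that
$\kappa(v)=c$ and that this value is known at cost $\rho-C\lg v$. Then $f(v)$
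is known at the same cost $\rho$.
\end{claim}

The relator (R4) at $v$ has length $O(\lg v)$. If the rule is guarded, replace
each occurrence of $e_\kappa(v)$ in the second argument of $W_0$ by $c$, and
then use the identity $W_0(x,c)=x$. This identity needs only the multiplication
table of $S$, and no information about $x$. By (C2) the total cost is at most
$\rho-C\lg v+O(\lg v)$. So for large $C$, with or without a guard,
$e_f(v)=W[v]$ holds at cost $\rho-1$. Hence
$\sigma e_f(v)\sim_\rho\sigma W[v]$. Now evaluate $\sigma W[v]$ from the left.
At each step the word begins with a letter of $S$, followed by a constant or by
some $e_{f_i}(v+h_i)^{\pm1}$, and we replace this initial segment by a single
letter of $S$. Every step takes place at the front of the word, so costs at
most $\rho$. We finish with the letter $\sigma f(v)$, which proves the Claim.

Consider $\theta_i(v)$, and put $j=\mu_i(v)$. Rules (a) and (b) reduce it to a
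value of $\theta_4$ at a point with last coordinate $j$. If $j\in\{0,-1\}$,
rules (a) and (d) determine that value. Otherwise, rules (a) and (c) reduce it
to a value of $\theta_3$ at a point with third coordinate $\lfloor j/2\rfloor$,
and we repeat with $\lfloor j/2\rfloor$ in place of $j$. This process ends, and
it need only visit points of norm $O(1+\norm v)$. Applying the Claim backwards
along this chain, with one value of $\rho$ throughout, shows that $\theta_i(v)$
is known at cost $O(\lg v)$. By (e), so are the guards.

If $v_4<0$, rule (f) now shows that the $\tau_i(v)$ are known at cost
$O(\lg v)$. If $v_4\geq0$, consider the points
$$v^*=(v_1,v_2,i,j)\qquad\text{with }\ 0\leq j\leq v_4,\quad|i-v_3|\leq v_4-j.$$
They have norm at most $2\norm v$. We can therefore choose a single
$\rho=O(\lg v)$ such that, at every $v^*$, the guards and the inputs of (g) are
known at cost $\rho-C\lg v^*$. By induction on $j$, using (g), (h) and the
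Claim, every coordinate of every $\tau(v^*)$ is known at cost $\rho$. This
includes $\tau(v)$. Rule (i) then deals with $\chi(v)$. Finally, for $g=(v,w)$
the relations (R3) remove the letters of $w$ one at a time. We conclude that
\begin{equation}\label{known}
e_f(g)=f(g)\quad\text{at cost }O(1+|g|)\qquad(f\in\FF_0,\ g\in\Lambda_0).
\end{equation}

\medskip\noindent\emph{Reading the output.}
Let $w$ be a reduced word of length at most $n$ that represents an element of
$N$. On input $w\cdot(1,1)$, the machine $\MM^*$ enters its accepting state at
some time $j$, with its head on some cell $i$, where $|i|\leq j$. Put
$g=((0,0,i,j),w)$. By \eqref{time} and Corollary~\ref{Lambda},
$$|g|_\Lambda=O(n+\log T(n)).$$
Since $\chi(gh_0)=c$, the relations (R2) and (R5) together with \eqref{known}
give
$$[y,c]=1\quad\text{at cost }O(n+\log T(n)),\qquad\text{where }
y=wbw^{-1}b^{-1}.$$
On the other hand, (B0) and (B1) give $c^{-1}yc=y^{-1}$ and $y^3=1$ at cost
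$O(1+n)$. So $y=1$ holds at cost $O(n+\log T(n))$. Conjugating by elements of
$S$ and taking products of bounded length, we obtain the relations (B2) for $w$
at a cost of the same order.

By Lemma~\ref{wreath} and (C3), there is a constant $C'$ such that every
null-homotopic word of $B$ of length at most $n$ costs $O(n+\log T(C'n))$. Now
consider the presentation of $H$ given by Lemma~\ref{hnn}. Its relators
involving $p$ are conjugates of the relations $e_f(g)=\ol{f(g)}$. These follow
from \eqref{known}, or from (R2) and a relation of $B$ of length $O(1+|g|)$.
The relations of $K$ have linear cost. So each of its relators of length at
most $n$ holds over $\PP$ at cost $O(n+\log T(C''n))$, for a constant $C''$.
That presentation has linear diameter. Hence $\PP$ presents $H$, and
$\Diam_\PP\preceq\log T$ by (C3).
\end{proof}


\section{Proofs of Theorem~\ref{thmC} and the corollaries}

We need two standard constructions. The first turns a language into a group.

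\begin{lemma}\label{language}
Let $\LL\subseteq\Sigma^*$ be accepted by a deterministic machine with time
function $T$, and put
$$\Gamma_\LL=\langle\Sigma,a,p\mid[p,waw^{-1}]=1\ \ (w\in\LL)\rangle.$$
A word $w\in\Sigma^*$ lies in $\LL$ if and only if $[p,waw^{-1}]=1$ in
$\Gamma_\LL$. The word problem of $\Gamma_\LL$ is accepted deterministically in
time polynomial in $n+T(n)$.
\end{lemma}

\begin{proof}
The elements $waw^{-1}$ with $w\in F(\Sigma)$ are a free basis for the normal
closure of $a$ in $F(\Sigma\cup\{a\})$. The group $\Gamma_\LL$ is the HNN
extension in which $p$ centralises the subgroup generated by those with
$w\in\LL$. The first assertion follows from Britton's Lemma.

To test whether $p^{\mp1}yp^{\pm1}$ is a pinch, check that $y$ lies in the
normal closure of $a$, write it in reduced form in this basis, and check that
every $w$ that occurs lies in $\LL$. These $w$ have length at most $\ell(y)$,
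and removing a pinch deletes two letters. Given an input of length $n$, perform
Britton reduction for $t=1,2,4,\ldots$ in turn, treating $w$ as a member of
$\LL$ only if it is accepted within $t$ steps. Accept if the result is freely
trivial. Only null-homotopic words are accepted, and all those of length $n$
are accepted once $t\geq T(n)$.
\end{proof}

The second is the diagonal argument behind the time hierarchy theorem
\cite{HS}.

\begin{lemma}\label{diagonal}
Let $T$ be the time function of a deterministic machine $\MM$. There is a
language $\LL$, accepted deterministically in time polynomial in $n+T(n)$, such
that $\log T\preceq\log T'$ for the time function $T'$ of every deterministic
machine that accepts $\LL$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the input alphabet of $\MM$ with new symbols $0,1,\#$ adjoined.
Fix a standard coding of the one-tape deterministic machines $\MM_z$ with input
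alphabet $\Sigma$ by words $z\in\{0,1\}^*$. Let $\LL$ consist of the words
$z\#x$ such that $\MM$ accepts $x$, say in $t$ steps, and $\MM_z$ does not
accept $z\#x$ within $t$ steps. Direct simulation accepts $\LL$ in time
polynomial in $n+T(n)$.

Suppose that $\MM_z$ accepts exactly $\LL$, and that $\MM$ accepts $x$ in $t$
steps. If $\MM_z$ accepted $z\#x$ within $t$ steps, then $z\#x\notin\LL$, which
is a contradiction. So $z\#x\in\LL$, and $\MM_z$ accepts it in more than $t$
steps. Hence the time function $T'$ of $\MM_z$ satisfies
$T(n)\leq T'(n+\ell(z)+1)$ for all $n$. A machine with several tapes can be
simulated on one tape with polynomial slowdown, which gives the general case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $G$ be finitely presented. The machine of Lemma~\ref{folding}, with
$\Gamma=G$, finds the cost $\rho$ of a null-homotopic word. Modify it so that
it counts to $2^\rho$ before accepting. Its time function then lies between
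$2^{\Diam_G(n)}$ and a polynomial in $n+2^{\Diam_G(n)}$, so its logarithm is
equivalent to $\Diam_G$.

Conversely, let $T$ be a time function and take $\LL$ as in
Lemma~\ref{diagonal}. By Lemma~\ref{language} and Theorem~\ref{thmB}, the group
$\Gamma_\LL$ embeds in a finitely presented group $G$ with
$\Diam_G\preceq\log T$. Run the machine of Lemma~\ref{folding} on the words
$[p,waw^{-1}]$. This accepts $\LL$ with a time function $T'$ such that
$\log T'\preceq\Diam_G$. Therefore $\log T\preceq\log T'\preceq\Diam_G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{complete}]
Padding an EXPTIME-complete language gives an EXPTIME-complete language $\LL$
that is decidable in time $2^{O(n)}$. By Lemma~\ref{language} and
Theorem~\ref{thmB}, $\Gamma_\LL$ embeds in a finitely presented group $G$ of
linear diameter. The map $w\mapsto[p,waw^{-1}]$ reduces $\LL$ to the word
problem of $G$, which lies in EXPTIME by Theorem~\ref{thmA}. The last assertion
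follows from the time hierarchy theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{spectrum}]
Both conditions hold for $\alpha=1$, so assume $\alpha>1$. Suppose
$\Diam_G\simeq n^\alpha$, and fix a finite presentation $\PP$ of $G$. Then
$C^{-1}n^\alpha\leq\Diam_\PP(n)\leq Cn^\alpha$ for some integer $C$ and all
large $n$. Let $k\geq\alpha$ be an integer. For large $n$ we can compute
$\Diam_\PP(n)$ in time $2^{O(n^k)}$, by testing every word of length at most
$n$ for membership of every $\NN_\rho$ with $\rho\leq Cn^k$. Take $n=2^{C'm}$,
where $C'$ is a large fixed integer. Then
$$\Bigl|\frac{\lfloor\log_2\Diam_\PP(n)\rfloor}{C'm}-\alpha\Bigr|
\ \leq\ \frac{1+\log_2C}{C'm}\ \leq\ \frac1m,$$
and the computation takes time $2^{2^{O(m)}}$.

Conversely, suppose a rational $\alpha_m$ within $1/m$ of $\alpha$ can be
computed in time $2^{2^{Cm}}$, with $C$ a positive integer. Consider the
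following machine. On an input of length $n\geq2^C$ it puts
$m=\lfloor(\log_2n)/C\rfloor$ and computes
$j=\lfloor\alpha_m\lfloor\log_2n\rfloor\rfloor$, which takes time $2^{O(n)}$.
It then counts to $2^{2^j}$ and accepts. Since $j=\alpha\log_2n+O(1)$, its time
function satisfies $\log T\simeq n^\alpha$. Theorem~\ref{thmC} provides the
group.
\end{proof}

\end{document}
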